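# Hearing a translation flow: a Halmos–von Neumann theorem in higher genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** An irrational linear flow on the torus is determined by its spectrum. We prove that the same holds for typical linear flows on translation surfaces with one singularity, in every genus, although these flows have no non-constant eigenfunctions. On a set of surfaces of full measure, two vertical flows with the same maximal spectral type are measurably isomorphic, up to reversing time. The proof renormalizes cutting sequences in order to read the periods of the surface from the weak limits of its Koopman operators.

## 1. Introduction

Davis, Pasquinelli and Ulcigrai [DPU] use renormalization to characterize cutting sequences on Bouw–Möller surfaces, and to recover the direction of a trajectory from its sequence. Here we show that a typical linear flow can be recovered from much less information, namely from its spectrum.

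Let $\mathcal H$ be the union over $g\ge2$ of the strata $\mathcal H(2g-2)$ of unit area translation surfaces with one singularity, with the Masur–Veech measure. Write $\varphi_s$ for the vertical flow on $M\in\mathcal H$, and $U_s$ for its Koopman operator on functions of mean zero.

**Theorem 1.1.** *There is a set $\mathcal G\subset\mathcal H$ of full measure such that, for all $M,M'\in\mathcal G$, the following are equivalent.*

1. *The two vertical flows have the same maximal spectral type.*
2. *Their Koopman representations are unitarily equivalent.*
3. *After possibly reversing time in one of them, they are measurably isomorphic.*
4. *After possibly reversing time in one of them, they are isomorphic to special flows over one interval exchange, under cohomologous piecewise constant roofs.*

The implications (4)⇒(3)⇒(2)⇒(1) are classical. The paper is devoted to (1)⇒(4).

### 1.1. The torus

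An irrational flow on the torus, whose cutting sequences are Sturmian, has discrete spectrum. Its eigenvalues form a group of rank two, from which one reads the periods of the torus. The theorem of Halmos and von Neumann [HvN] says that any ergodic system with discrete spectrum is determined by its spectrum. Without discreteness this fails, as Anzai showed [A]. The classical weakly mixing systems for which it survives are the Gaussian systems of Foiaş and Strătilă [FS].

### 1.2. Higher genus

Translation flows are never mixing [K], but in genus at least two almost all of them are weakly mixing [AF].

The closest earlier result is due to Chaika [C]: any fixed ergodic transformation is spectrally disjoint from almost every interval exchange. For flows, almost every pair is disjoint [CG]. See [BFR] for the comparison of a flow with its inverse, and [BU] for rescalings of smooth flows. Clark and Sadun [CS] study the effect of changing the roof over a substitution.

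A statement about almost every pair says that each spectral class has measure zero. Theorem 1.1 identifies the classes inside $\mathcal G$. In particular $M'$ may depend on $M$ in an arbitrary way. Its proof also shows that the spectrum determines the genus and the component of the stratum.

### 1.3. Structure and outline of the paper

After some background (§2), we show that a cutting sequence is determined by the coarse shape of one of its Birkhoff sums (§3). In §4 we prove that $U_s$ can stay weakly away from zero only when many trajectories of length $s$ have almost the same homology class. In §5 we examine that class at intermediate scales.

In §6 we compare two surfaces with the same spectrum and obtain a rational isomorphism between their homology groups. In §7 we show that it comes from an isomorphism of flows.

The weak limits go back to Katok's argument [K], and §6 is in the spirit of Veech's criterion for eigenvalues [V2]. The shapes in §3 are Bufetov's cocycles [B], whose graphs are the limit shapes of [MMY].

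## 2. Background

Throughout, $d=2g$, and $|E|$ is the normalized area of $E\subset M$.

### 2.1. Renormalization

Let $x,y:H_1(M,\mathbb R)\to\mathbb R$ be the horizontal and vertical periods. Put $g_t=\mathrm{diag}(e^t,e^{-t})$, and let $\|\cdot\|_t$ be the Hodge norm of $g_tM$ on homology. The function $t\mapsto\log\|v\|_t$ is $1$-Lipschitz [F], and
$$|x(v)|\le e^{-t}\|v\|_t,\qquad |y(v)|\le e^{t}\|v\|_t .$$

We use the following facts about almost every $M$.

* Both $x$ and $y$ are injective on $H_1(M,\mathbb Q)$. The horizontal and vertical flows are minimal, uniquely ergodic [M, V1] and weakly mixing [AF].
* The flow $g_t$ is ergodic on each component [M, V1], so both half-orbits of $M$ are dense in its component.
* The Lyapunov exponents of $\|\cdot\|_t$ are nonzero [F] and simple [AV], and the extreme ones are $\pm1$.

Write $H_1(M,\mathbb R)=E^+\oplus E^-$ and $v=v^++v^-$, where $E^\pm$ is contracted as $t\to\pm\infty$. Then $y$ vanishes on $E^-$ and $x$ vanishes on $E^+$.

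**Convention.** A statement involving auxiliary constants holds *for most $t$* if, for every $\varepsilon>0$, the constants can be chosen so that it fails only on a set of upper density at most $\varepsilon$. By the ergodic theorem, a property that almost every surface has with some constants holds on $g_tM$ for most $t$. We use only countably many such properties.

### 2.2. Classes of arcs

Two vertical arcs are *parallel* if they are opposite sides of an immersed rectangle that avoids the singularity.

Bufetov [B, §§1.2–1.3] identifies the unstable space in cohomology with the holonomy invariant Hölder cocycles over the vertical flow. He identifies the stable space with those over the horizontal flow. We use this in dual form.

For almost every $M$, each vertical arc has a *class* in $E^+$ and each horizontal arc has a class in $E^-$, with these properties:

* Classes are additive, equivariant under $g_t$, and uniformly small on short arcs.
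* Parallel arcs have the same class.
* The homology class of a closed curve made of horizontal and vertical arcs is the sum of their classes.

Let $A(p,s)\in E^+$ be the class of the arc from $p$ to $\varphi_sp$. Thus $y(A(p,s))=s$.

### 2.3. Cutting sequences

Up to a null set, $\mathcal H$ is covered by countably many zippered rectangle charts [V1]. In each chart the vertical flow is the special flow over an exchange of $d$ intervals, with normalized lengths $\lambda$, under a roof $h$ in an open subset of $\mathbb R_+^d$. The measure class is Lebesgue in $(\lambda,h)$. Moreover $H_1(M,\mathbb Z)=\mathbb Z^d$ and $y(w)=\langle h,w\rangle$.

Let $X$ be the closure of the set of cutting sequences, with shift $S$ and invariant probability $\mu$. These depend only on $\lambda$. Points of $M$ are pairs $(z,\sigma)$ with $0\le\sigma<h_{z_0}$, and we identify $z$ with $(z,0)$.

Let $P_n(z)\in\mathbb Z^d$ count the letters of $z_0\dots z_{n-1}$, extended as a cocycle to $n<0$. If $m(z)$ letters are completed in time $s$, then
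$$A(p,s)=P_{m(z)}(z)+O(1)\quad\text{for $p$ above $z$}.$$
By unique ergodicity, $n$ letters take time $(\bar h+o(1))n$ uniformly in $z$, where $\bar h=\langle h,\lambda\rangle$.

Arcs with the same word are parallel. Conversely, parallel arcs have the same word, apart from boundedly many letters at their ends. Finally, every word of length $n$ occurs at a position in $(-n,0]$ in one of $d$ *reference sequences*, the codings of the left endpoints of the intervals.

### 2.4. Loops

For $v\in H_1(M,\mathbb Z)$, let $E(v)$ be the set of points from which the path that moves vertically by $y(v)$, and then horizontally by $x(v)$, closes up in the class $v$. Put
$$c(v)=|E(v)|,$$
and put $c(v)=0$ if $v$ is not integral. The function $c$ is even, and it is unchanged by diagonal matrices.

For fixed $v$, it is continuous in the surface. Indeed, almost every such path avoids the singularity, and then both closing up in the class $v$ and failing to do so persist under small deformations.

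The horizontal side of a loop can be flowed vertically until it meets the singularity. Hence
$$|E(v)\setminus\varphi_\sigma E(v)|\le C|\sigma|\,|x(v)|.\tag{2.1}$$

### 2.5. Surfaces with one cylinder

Suppose $Y\in\mathcal H(2g-2)$ is a single horizontal cylinder, with core $\gamma_*$. Label its horizontal saddle connections $0,\dots,m$, where $m=2g-2$, and let $\ell_a$ be their lengths. Reading the top and the bottom of the cylinder from the label $0$ gives two orders on $\{1,\dots,m\}$.

Put $\Omega_{ab}=1$ if $b$ precedes $a$ on top and follows it on the bottom. Put $\Omega_{ab}=-1$ in the opposite case, and $\Omega_{ab}=0$ otherwise. A pair is *inverted* if $\Omega_{ab}\ne0$.

Let $\gamma_a$ be a closed geodesic crossing the cylinder once, through $a$. For $a\neq0$ choose it disjoint from $\gamma_0$. These curves and $\gamma_*$ form a basis of homology, and
$$x(\gamma_a)-x(\gamma_0)=\sum_{b\ge1}\Omega_{ab}\ell_b .\tag{2.2}$$

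For example, in genus two the orders are $12$ and $21$, and $\Omega$ determines them. In general it does not, but we have the following.

**Lemma 2.1.** *Every component of $\mathcal H$ contains one-cylinder surfaces whose two orders are determined by $\Omega$, up to rotating the surface by $\pi$.*

*Proof.* Split $\{1,\dots,m\}$ into consecutive blocks $I,J,K$. Take the top order $IJK$ and the bottom order $\bar K\bar I\bar J$, where a bar reverses a block. All pairs are inverted except those in $I\times J$.

The matrix $\Omega$ gives the order of each inverted pair. No element of $J$ can lie between two elements of $I$, since those two would then not be inverted. The same holds with $I$ and $J$ exchanged. So the only other pair of orders with this matrix is $JIK$, $\bar K\bar J\bar I$, which is the rotated surface.

The spin quadratic form equals $1$ on simple closed regular geodesics. The classes $\gamma_a-\gamma_0$ are orthogonal to $\gamma_0$ and $\gamma_*$. On $\sum_{a\in Z}(\gamma_a-\gamma_0)$, the form counts the inverted pairs in $Z$ modulo $2$. Since $(-1)^{n(n-1)/2}=\operatorname{Re}[(1-i)i^n]$, its Gauss sum on the span of these classes is
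$$\operatorname{Re}\Big[(1-i)(1+i)^{|K|}\sum_{Z\subset I}i^{|Z|}\big(1+(-1)^{|Z|}i\big)^{|J|}\Big].$$

For $(|I|,|J|)=(0,0)$ this is $\pm2^{m/2}$. It has the same value for $(1,4)$ and the opposite value for $(2,2)$. In all three cases the form is therefore nondegenerate. Thus homology has rank at least $m+2$, which forces genus $g$ and a single singularity.

The hyperelliptic involution fixes each saddle connection and reverses their order. So the surface lies in the hyperelliptic component exactly when all pairs are inverted, which is the first case. The case $(2,2)$ exists for $g\ge3$ and the case $(1,4)$ for $g\ge4$, and they have opposite spin parities. By [KZ] this accounts for all components. ∎

## 3. Recognizing a word from its shape

For a typical surface $Y$, let $b$ span the Oseledets line of the second largest exponent in cohomology. Put $\Phi(p,s)=b(A(p,s))$.

**Lemma 3.1.** *For almost every $Y$, all $0<T_1<T_2$ and all $\delta>0$, there is $\varepsilon>0$ with the following property. If $|\Phi(p,s)-\Phi(q,s)|\le\varepsilon$ for $|s|\le T_2$, then for some $|r|\le\delta$ the arcs $\varphi_{[-T_1,T_1]}p$ and $\varphi_{[r-T_1,r+T_1]}q$ are parallel.*

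*Proof.* The backward orbit of $Y$ accumulates on a one-cylinder surface. So $Y$ contains a cylinder, with core $\gamma_*$, such that vertical trajectories alternate between *runs* across it, of duration $H$, and *passages* outside it, of duration at most $\ell$. We may require
$$|y(\gamma_*)|\le\ell\le H/100,\qquad H<(T_2-T_1)/10 .$$

The incoming separatrices cut the core into $2g-1$ arcs, which define the *types* of passages. The corresponding first return loops $\gamma_a$ form, with $\gamma_*$, a basis of homology.

Along a run, the graph of $\Phi(p,\cdot)$ lies on a translate of a fixed graph $\Gamma$ with period $(y(\gamma_*),b(\gamma_*))$. If $\Gamma$ were a line, minimality of the horizontal flow would make $b$ a multiple of $y$. So the group $\Sigma$ of translations preserving $\Gamma$ consists of rational multiples of this period. Two translates of $\Gamma$ that agree over an interval of length $\ell$ coincide.

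A passage of type $a$ changes the translate by $(y(\gamma_a),b(\gamma_a))$ modulo $\Sigma$. These jumps are nonzero and pairwise distinct, because $y$ is injective on rational classes.

Now take $p_n,q_n$ satisfying the hypothesis with $\varepsilon_n\to0$. After extraction, $\Phi(p_n,\cdot)$ and $\Phi(q_n,\cdot)$ tend to one function $F$, and the types and times of all passages converge.

At a limiting passage of the first trajectory, the graph of $F$ changes translate. So the second trajectory has a passage starting within $3\ell$ of it, with the same jump, and hence of the same type.

Two passages of the same type are parallel after a time shift $r_n$ with $|r_n|\le5\ell$. This parallelism extends along both adjacent runs, up to $2\ell$ from their far ends.

Let $r$ be a limit point of $r_n$. Then $F(\sigma+r)-F(\sigma)$ is constant on an interval extending $30\ell$ on both sides of the passage. Looking at the first run, we see that the corresponding translation belongs to $\Sigma$. If $r\ne0$, periodicity would keep the graph on one translate across the passage, which is false. So $r_n\to0$.

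The shifts at consecutive passages differ by a multiple of $y(\gamma_*)$, so they are eventually equal. The rectangles then join into one, and the conclusion holds for large $n$. ∎

Given $b\in\mathbb R^d$, put
$$B_n(z)=\langle b,P_n(z)\rangle,\qquad D_j=\max\{|B_n(z)|:z\in X,\ |n|\le2^j\}.$$
Given $J$, a pair $(z,z')$ *breaks at $j$* if $|B_n(z)-B_n(z')|>100D_{j-J}$ for some $|n|\le2^{j+2}$.

**Lemma 3.2.** *For almost every $\lambda$ there is $b$ such that each of the following holds for most $j$, with $J$ as the auxiliary constant.*

* (a) *For any given $Q$, we have $D_{j+J}\ge QD_j$.*
* (b) *Distinct occurrences of a word of length $2^j$ are at least $2^{j-J}$ apart.*
* (c) *For any given $K$, if $(z,z')$ does not break at $j$, then $z_{[-2^j,2^j]}=z'_{[i-2^j,i+2^j]}$ for some $|i|\le2^{j-K}$.*

*In particular $D_j\ge2^{\vartheta j}$ for some $\vartheta>0$ and all large $j$.*

*Proof.* Choose one typical roof over $\lambda$, giving a surface $M$, and let $b$ be its second Oseledets class. On $Y=g_tM$ with $e^t=\bar h2^j$, words of length $2^j$ become arcs of length $1+o(1)$, and $B$ becomes a multiple of $\Phi$.

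The supremum of $|\Phi|$ over arcs of length at most $T$ tends to $\infty$ as $T\to\infty$ [B, §1.3]. This gives (a). It tends to $0$ as $T\to0$, which with Lemma 3.1 gives (c).

Two occurrences of a word bound a rectangle of height about $1$ on $Y$. Its width is bounded in terms of $Y$, by minimality of the horizontal flow. The loop joining two nearby occurrences therefore has bounded length. Its vertical period is nonzero, and so is bounded below. This gives (b).

These properties of $Y$ are insensitive to changing $t$ by a bounded amount, so we may restrict to integer $j$. The last assertion follows from (a). ∎

We fix this $b$. From now on it does not vary with $h$.

## 4. Weak limits and homology

Fix a small $\alpha>0$.

**Definition 4.1.** The *cluster* for the time $s$ with *center* $e\in E^+$ is the set
$$\{p:\|A(p,s)-e\|_0\le s^\alpha\}.$$
Let $a(s)$ be the largest area of a cluster for $s$.

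For example, $E(v)$ lies in the cluster for $y(v)$ with center $v^+$. The goal of this section is the following result.

**Proposition 4.2.** *For almost every $M$:*

* (a) *For every $\alpha>0$, if $s_n\to\infty$ and $U_{s_n}\to W$ weakly, then $\|W\|\le\liminf a(s_n)$.*
* (b) *Given $r$ and $\alpha'>0$, the following holds for all small $\alpha$, all $\kappa>0$ and all large $R$. Suppose $s_1,\dots,s_r\in[\sqrt R,R]$ have clusters of area at least $\kappa$, with centers $e_i$. If integers $|n_i|\le R^\alpha$ satisfy $|\sum n_is_i|\le R^\alpha$, then $\|\sum n_ie_i\|_0\le R^{\alpha'}$.*

We fix a typical $\lambda$ and prove this for almost every $h$ in a compact box.

### 4.1. Counting breaks

For a given time $s$, put $\Delta(z)=B_{m(z)}(z)$. We say that $z$, or a point above it, breaks at $j$ if $(z,S^{m(z)}z)$ does.

Suppose $|l|\le2^{j+2}$. Then
$$\Delta(S^lz)-\Delta(z)=B_{l'}(S^{m(z)}z)-B_l(z),\qquad l'=l+o(2^j),$$
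uniformly in $z$ and $s$. For large $j$ this has two consequences:

* $\Delta$ varies by at most $3D_j$ over $2^j$ steps.
* If $z$ breaks at $j$, then $\Delta$ changes by more than $99D_{j-J}$ within $2^{j+2}$ steps.

The next lemma is a mean porosity estimate; compare [KR].

**Lemma 4.3.** *Let $k$ be large, let $z\in X$ and $\beta\in\mathbb R$, and put $F=\{i:|\Delta(S^iz)-\beta|\le20D_k\}$. For every interval $I\subset\mathbb Z$,*
$$\sum_{k+J\le j\le\log_2|I|}\#\{i\in F\cap I: S^iz\text{ breaks at }j\}\le C2^J|I| .$$

*Proof.* If $i\in F$ breaks at $j$, then an interval of radius $2^{j-J}$, centered within $2^{j+2}$ of $i$, misses $F$.

Let $Z_j$ be the set of integers whose distance to $F$ lies in $[2^{j-J-2},2^{j-J-1})$. At least $2^{j-J-2}$ points of $Z_j$ lie within $2^{j+2}$ of $i$. By double counting, the $j$th term is at most $2^{J+6}|Z_j\cap9I|$, where $9I$ is the concentric dilate of $I$. The sets $Z_j$ are disjoint. ∎

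Averaging over $z$, we obtain for any cluster $E$ and large $s$
$$\sum_{j\ge(2\alpha/\vartheta)\log_2s}|\{p\in E:p\text{ breaks at }j\}|\le C2^J.\tag{4.1}$$

Let $\mathcal M(z,n)$ be the set of $m\in[0,2^n]$ such that $(z,S^mz)$ breaks at no more than $\varepsilon_1n$ values $j\le n$. This set does not depend on $h$.

**Lemma 4.4.** *For every $\varepsilon>0$ one can choose $J$ and $\varepsilon_1>0$ so that, for each $r$ and almost every $h$, the following holds outside a set of $(z_1,\dots,z_r)$ whose measure tends to zero as $n\to\infty$. If*
$$u=\sum n_iP_{m_i}(z_i),\qquad m_i\in\mathcal M(z_i,n),\qquad |n_i|\le2^{\varepsilon n},\qquad |y(u)|\le2^{2\varepsilon n},$$
*then $|u|\le2^{(2r+3)\varepsilon n}$.*

*Proof.* We first arrange that $|\mathcal M(z,n)|\le2^{\varepsilon n}$ for large $n$. Choose a constant $J_0$ in Lemma 3.2(b), then $K\gg J_0/\varepsilon$, then $J$ in Lemma 3.2(c). Make both exceptional sets have upper density at most $\varepsilon/8$, and put $\varepsilon_1=\varepsilon/8$.

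Let $m\in\mathcal M(z,n)$. For all but $\varepsilon n/2$ values $j\le n$, the position $m$ is within $2^{j-K}$ of an occurrence of $z_{[-2^j,2^j]}$, and these occurrences are $2^{j-J_0}$ apart. For such $j$, an interval of length $2^j$ contains at most $2^{J_0+3}$ possible subintervals of length $2^{j-K}$ for $m$.

Some residue class modulo $K$ contains at most $\varepsilon n/(2K)$ exceptional values of $j$. Choosing the class, its exceptional values and the successive subintervals gives
$$|\mathcal M(z,n)|\le C_K\,2^{(J_0+4)n/K+\varepsilon n/2}\le2^{\varepsilon n}.$$

For fixed $z_i$ there are thus $O(2^{2r\varepsilon n})$ vectors $u$. The set of $h$ with $|\langle h,u\rangle|\le2^{2\varepsilon n}$ has measure $O(2^{2\varepsilon n}/|u|)$. So the assertion fails on a set of $(h,z_1,\dots,z_r)$ of measure $O(2^{-\varepsilon n})$. This is summable in $n$, and Fubini's theorem concludes the proof. ∎

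*Proof of Proposition 4.2(b).* Take $\varepsilon=\alpha'/(2r+4)$, and take $2^n$ to be a suitable bounded multiple of $R$. Let $\alpha<\min(\varepsilon,\vartheta\varepsilon_1/4)$.

By (4.1), half of each cluster lies above points $z$ with $m(z)\in\mathcal M(z,n)$. Choose one such point for each cluster, with the tuple outside the exceptional set of Lemma 4.4. Then $P_{m_i}(z_i)=e_i+O(R^\alpha)$ and $y(P_{m_i}(z_i))=s_i+O(1)$, so the lemma applies. ∎

### 4.2. Varying the roof

A *test function* $f(z,\sigma)$ is a polynomial in $\sigma$, with rational coefficients depending on finitely many letters of $z$, minus its mean. For each $h$, test functions form a countable dense set of real functions of mean zero.

Let $w$ be the letter count of a word, and write $|w|$ for the length of that word. With $R=2^k$, put
$$\mathcal C_k(h;z,w)=\frac1R\int_0^{y(P_R(z))}f(\varphi_\sigma z)\,f(\varphi_{\sigma+y(w)}z)\,d\sigma .$$

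**Lemma 4.5.** *For each $k$, let $\mathcal P_k$ be a set of at most $C$ pairs $(z,w)$, independent of $h$, with*
$$|w|\le C2^k,\qquad|\langle b,w\rangle-B_{|w|}(z)|\ge5D_k.\tag{4.2}$$
*For almost every $h$ and every $\kappa>0$, the set of $k$ with $\max_{\mathcal P_k}|\mathcal C_k|\ge\kappa$ has density zero.*

*Proof.* Fix $\delta>0$ and a weakly mixing roof $h_0$. Put
$$G_h(z,q)=\frac1{n_0}\Big|\int_0^{y(P_{n_0}(z))}f(\varphi_\sigma z)f(\varphi_\sigma q)\,d\sigma\Big| .$$
By Cauchy–Schwarz and weak mixing, $\int G_{h_0}(z,q)\,dq<\delta$ for all $z$ once $n_0$ is large. This remains true for $h$ in a ball around $h_0$. Up to $o(1)$, the quantity $|\mathcal C_k|$ is at most the average of $G_h(S^iz,q_i)$ over multiples $i$ of $n_0$ below $R$, where $q_i=\varphi_{y(w)}S^iz$.

Now move the roof along a line $h+\xi b$. While $q_i$ lies in the $l$th letter of $S^iz$, its height in that letter changes with velocity $\langle b,w\rangle-B_l(S^iz)$. Since $l=|w|+o(R)$, (4.2) shows that this velocity has modulus between $2D_k$ and $C'D_k$. It changes by $O(1)$ from one letter to the next.

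Let $\xi$ cross an interval of length between $\Lambda/D_k$ and $2\Lambda/D_k$. The roof changes by $o(1)$, while $q_i$ describes an orbit segment of length at least $\Lambda$ at asymptotically constant speed. For $\Lambda$ large, unique ergodicity shows that the average of $|\mathcal C_k|$ over this interval is at most $2\delta$ for all large $k$.

The same bound on velocities shows that $\mathcal C_k$ is $O(D_k)$-Lipschitz in $\xi$. So the set where $\max|\mathcal C_k|\ge\kappa$ lies in a union $Z_k$ of dyadic intervals of length comparable to $\kappa/D_k$, on which $\max|\mathcal C_k|\ge\kappa/2$. The set $Z_k$ has relative measure at most $4C\delta/\kappa$ in each dyadic interval of length at least $\Lambda/D_k$.

Apply Lemma 3.2(a) with $Q\gg\Lambda/\kappa$, and discard a set of $k$ of upper density at most $\delta$. Within each residue class modulo the resulting constant $J$, the event $Z_k$ has conditional probability at most $4C\delta/\kappa$ given the earlier ones. By the martingale strong law, almost every $\xi$ lies in $Z_k$ with upper frequency at most $4C\delta/\kappa+\delta$.

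Countably many of our balls cover almost every roof, and $\delta$ is arbitrary. ∎

### 4.3. Proof of Proposition 4.2(a)

Let $f,f'$ be test functions, scaled to be bounded by $1$, and put $F=f'\cdot(f\circ\varphi_s)$. Fix $\kappa>0$. Let $G$ be the set of points at which all forward averages of $F$ are at least $\kappa$, and let $G_0$ be its projection to $X$. The maximal ergodic theorem gives
$$\int F\le\int_G|F|+\kappa.\tag{4.3}$$

Take $\varepsilon<\alpha/16$, and let $J,\varepsilon_1$ be given by Lemma 4.4.

**Claim.** *For every $\eta>0$ there is $Q$ such that, for every $L$, the following holds for all $k$ outside a set of upper density at most $\eta$ that is independent of $s$. The points of $G_0$ with at least $Q$ breaks in $[k+J,k+L]$ have measure at most $\eta$.*

Put $R=2^k$, and suppose that this measure exceeds $\eta$. Then for some $z$, more than $\eta2^{k+L}$ indices $i\in[0,2^{k+L})$ give such points $S^iz$.

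By Lemma 4.3, each interval of radius $20D_k$ contains $\Delta(S^iz)$ for at most $C2^J2^{k+L}/Q$ of these indices. So, if $Q$ is large, we can select any prescribed number of them whose values of $\Delta$ are pairwise more than $20D_k$ apart.

Fix $\zeta\ll\kappa^2$. Locate the $2R$ letters following each selected index in a reference sequence. By the pigeonhole principle, we may assume that $N\ge8/\kappa^2$ of these words lie in one reference sequence, within $\zeta R$ of each other. Advance each of these indices by at most $\zeta R$, so that all are followed by the same word of length $3R/2$. Their values of $\Delta$ remain more than $14D_k$ apart.

Let $T$ be the time taken by the first $R$ letters of this word. For the $N$ new indices $i$, consider the functions
$$f_i(\sigma)=f(\varphi_{s+\sigma}S^iz)\in L^2[0,T].$$
The functions $f'(\varphi_\sigma S^iz)$ agree, except near $\sigma=0$. By the definition of $G$, each $f_i$ has inner product at least $\kappa T/2$ with this common function. Hence $\|\sum f_i\|^2\ge N^2\kappa^2T/4$, and so
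$$\langle f_i,f_{i'}\rangle\ge\kappa^2T/8\quad\text{for some }i<i'.\tag{4.4}$$

Put $w=P_{i'-i}(S^iz)$ and $z^*=S^{i+m(S^iz)}z$. The left side of (4.4) equals $R\,\mathcal C_k(h;z^*,w)+o(R)$. The separation of the values of $\Delta$ gives $|\langle b,w\rangle-B_{|w|}(z^*)|\ge13D_k$.

It remains to place this pair in a bounded list that is independent of $h$ and $s$.

* **The vector $w$.** Copy the word containing both occurrences into a reference sequence. Advancing both occurrences by less than $R/2$ does not change $w$, so we may assume that the first starts at a multiple of $R/2$. They still share $R$ letters. When Lemma 3.2(b) holds at $k$, this leaves boundedly many possibilities for $w$.
* **The point $z^*$.** Copy the relevant portion of $z^*$, of length $O(2^{k+L})$, into a reference sequence. Move its origin to a multiple of $\lfloor\zeta R\rfloor$. This changes $\mathcal C_k$ by $O(\zeta)$, and (4.2) still holds.

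Thus (4.4) contradicts Lemma 4.5, except for $k$ in a set of density zero or in the exceptional set of Lemma 3.2(b). The claim follows.

Take $2^n$ comparable to $s$, and sum the claim over $k\le n$. The integral over $G_0$ of the number of breaks $j\le n$ is at most
$$n\,\frac{Q+2\eta L}{L-J}+o(n).$$
Taking $\eta$ small and then $L$ large, we see that this integral is $o(n)$. So $m(z)\in\mathcal M(z,n)$ on $G_0$, apart from a set of measure $o(1)$.

Apply Lemma 4.4 with $r=2$ and coefficients $1,-1$. For some center $e$, all of $G$ except area $o(1)$ satisfies $\|A(p,s)-e\|_0\le s^{\alpha/2}$.

Let $E$ be the union of the orbit segments of length $s^{\alpha/2}$ starting at these points. It lies in a cluster. Since $E$ and $\varphi_sE$ are unions of long orbit segments, the ergodic theorem and Cauchy–Schwarz give
$$\int_E|F|\le a(s)\,\|f\|_2\|f'\|_2+o(1).$$
Insert this in (4.3) and let $\kappa\to0$. ∎

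### 4.4. The spectral input

Primes now refer to a second typical surface $M'$. The next statement is our only use of the spectrum.

**Corollary 4.6.** *Suppose $M$ and $M'$ have the same maximal spectral type. If $y(v_n)>0$, $x(v_n)\to0$ and $\inf c(v_n)>0$, then*
$$a'(y(v_n))\ge c(v_n)-o(1).$$

*Proof.* Only finitely many classes have bounded length, so $y(v_n)\to\infty$. Pass to a subsequence along which $c(v_n)\to c$, $U_{y(v_n)}\to W$ and $U'_{y(v_n)}\to W'$.

By (2.1) and ergodicity, the indicators of $E(v_n)$ tend weakly to the constant $c$. On $E(v_n)$, the map $\varphi_{y(v_n)}$ moves points by at most $|x(v_n)|$. For a small square $Z$ and $f=1_Z-|Z|$, it follows that $\langle Wf,f\rangle\ge c|Z|-|Z|^2$. Hence $\|W\|\ge c$.

Both $W$ and $W'$ are given by the weak-$*$ limit of the functions $\omega\mapsto e^{i\omega y(v_n)}$ in $L^\infty$ of the common spectral type. So $\|W'\|=\|W\|$, and Proposition 4.2(a) applies. ∎

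## 5. Clusters at intermediate scales

Let $\theta>0$ be smaller than $\vartheta$ and than the moduli of all exponents. Put $\delta=\theta/10$, and assume $\alpha<\theta\delta/3$.

**Lemma 5.1.** *Let $\varepsilon_0,\eta>0$. There are a set $\mathcal J$ of lower density at least $1-\varepsilon_0$ and a constant $C$ with the following properties. Let $E$ be a cluster of area at least $\kappa$, with center $e$, for a sufficiently large time $s$. Consider only times $\tau\in\mathcal J$ with $\tau\ge\delta\log s$.*

* (a) *Among any $C/\varepsilon$ such times that are $1$-separated, there is one at which some integral class $u$ satisfies $\|e-u\|_\tau\le\eta$ and $|E\setminus E(u)|\le\varepsilon$.*
* (b) *Suppose an integral class $u$ satisfies $|E\,\triangle\,E(u)|\le\kappa/C$ and $e^\tau|x(u)|\le\kappa/C$. Then $e$ is within $\eta$ of an integral class for $\|\cdot\|_\tau$.*

*Proof.* Decreasing $\eta$, we may assume that nonzero integral classes have norm greater than $2\eta$ at the times of $\mathcal J$.

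By minimality of the vertical flow, tall rectangles avoiding the singularity are thin. So for most $\tau$ there is a constant $\Lambda$ such that, on $g_\tau M$, the horizontal side of any such rectangle of height $\Lambda$ has a class of norm at most $\eta/3$. Define $j$ by $\bar h2^j\in[\Lambda e^\tau,2\Lambda e^\tau)$, and apply Lemma 3.2(c) with $K$ large.

Suppose $p$ does not break at $j$. Then $\varphi_sp$ is joined to $p$ by a vertical arc of length $O(\Lambda2^{-K})$ on $g_\tau M$, followed by such a horizontal side. So $p\in E(u)$ for an integral class $u$ with $\|A(p,s)-u\|_\tau\le2\eta/3$.

If also $p\in E$, then $\|A(p,s)-e\|_\tau=O(s^\alpha e^{-\theta\tau})=o(1)$. Therefore $\|e-u\|_\tau\le\eta$, and this determines $u$. Now (a) follows from (4.1).

For (b) it suffices to find one point of $E$ that does not break at $j$. Suppose that all of them break. As in Lemma 4.3, each then spends a proportion at least $2^{-J-5}$ of the times $|\sigma|\le\bar h2^{j+3}$ outside $E$. So $|E\setminus\varphi_\sigma E|\ge2^{-J-5}\kappa$ for one such $\sigma$. For large $C$ this contradicts (2.1) and the hypotheses on $u$. ∎

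**Lemma 5.2.** *Fix $\varepsilon,\kappa,C_1>0$ and an integer $N$. For most $t$, with an auxiliary constant $\eta>0$, the following holds. Let $v\in N^{-1}H_1(M,\mathbb Z)$ satisfy $\|v\|_t\le C_1$. Let $E$ be a cluster of area at least $\kappa$ for a time in $[e^t/C_1,C_1e^t]$, whose center satisfies $\|e-v^+\|_t\le\eta$. Then $v$ is integral and $c(v)\ge|E|-\varepsilon$.*

*Proof.* Use Lemma 5.1 with a constant $\eta_0$ so small that nonzero classes of $N^{-1}H_1(M,\mathbb Z)$ have norm greater than $3\eta_0$ on $\mathcal J$.

For most $t$ there are constants $K_1<K_2$ with two properties. First, $\|v^-\|_\tau\le\eta_0$ for $\tau\le t-K_1$. Second, $[t-K_2,t-K_1]$ contains enough times of $\mathcal J$ for Lemma 5.1(a).

Take $\eta=\eta_0e^{-K_2}$. The class $u$ given by that lemma satisfies $\|u-v\|_\tau\le3\eta_0$. So $u=v$. ∎

## 6. Recognizing the periods

From now on, $M$ and $M'$ are typical and have the same maximal spectral type. We take $\theta$ and $\delta$ valid for both. We take $\alpha$ small enough for §5, and for Proposition 4.2(b) on both surfaces with $r=d+1$ and $\alpha'=\theta\delta/2$.

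The forward orbit of a typical surface accumulates on a vertical one-cylinder surface. It therefore has infinitely many classes with $c(v)\ge3/4$ and $x(v)\to0$. Their directions tend to the asymptotic cycle, which lies in no rational hyperplane. So they span homology.

Thus for most $t$ there are independent integral classes $v_1^t,\dots,v_d^t$ on $M$ with
$$\|v_i^t\|_t\le C_1,\qquad y(v_i^t)\ge e^t/C_1,\qquad c(v_i^t)\ge3/4 .$$
Let $e_i^t$ be the center of a largest cluster *on $M'$* for the time $y(v_i^t)$. By Corollary 4.6, this cluster has area at least $c(v_i^t)-o(1)$.

### 6.1. The centers are almost integral

**Lemma 6.1.** *Fix $C_1$, $\varepsilon_0$ and $\eta<1/2$, and let $\mathcal J'$ be given by Lemma 5.1 for $M'$. For most $t$, with an auxiliary constant $K$, the following holds whenever the $v_i^t$ are defined. For every $\tau\in\mathcal J'\cap[2\delta t,t-K]$, each $e_i^t$ is within $\eta$ of an integral class for $\|\cdot\|'_\tau$.*

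*Proof.* Write $v=v_i^t$, let $E'$ be its cluster on $M'$, and take $\varepsilon$ small. Given a large $K_1$, for most $t$ Lemma 5.1(a) applies at some time in $[t-K_2,t-K_1]$. It gives an integral class $u$ on $M'$ with
$$|E'\setminus E'(u)|\le\varepsilon,\qquad |y'(u)-y(v)|\le e^{t-K_1},\qquad |x'(u)|\le e^{K_2-t}.$$

Now use Corollary 4.6 in the opposite direction. The time $y'(u)$ has a cluster on $M$ of area at least $c'(u)-\varepsilon>1/2$. This cluster meets $E(v)$. Its center therefore differs from $v^+$ by the class of an arc of length at most $e^{-K_1}$ on $g_tM$, plus $o(1)$.

If $K_1$ was chosen large enough, Lemma 5.2 gives
$$c'(u)\le c(v)+2\varepsilon\le|E'|+3\varepsilon .$$
Hence $|E'\triangle E'(u)|\le5\varepsilon$, and Lemma 5.1(b) finishes the proof. ∎

### 6.2. A single rational map

**Proposition 6.2.** *There is an isomorphism $L:H_1(M,\mathbb Q)\to H_1(M',\mathbb Q)$ such that $x'\circ L$ is a nonzero multiple of $x$, and $y-y'\circ L$ vanishes on $E^+$.*

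The idea is to round the centers to integral classes. A rounding error becomes visible at some finer scale $\tau$, and this scale moves with $t$. Lemma 6.1 leaves it too little room to move.

*Proof.* **Step 1: constants.** Fix $\varepsilon_2>0$, small in terms of $\delta$ and the genus $g'$ of $M'$. Each restriction on $t$ or $\tau_0$ below discards a set of upper density $O(\varepsilon_2)$. Put $\beta=\min(\theta\delta/10,\alpha/2)$.

Let $o_1,\dots,o_d$ be an Oseledets basis for $M$. We restrict to times $t$ with these properties:

* The surface $g_tM$ lies in a fixed compact set.
* Both $(v_i^t)$ and $(o_k/\|o_k\|_t)$ are bases of bounded distortion for $\|\cdot\|_t$.
* The index of the lattice spanned by the $v_i^t$ divides a fixed integer $N$.
* For a fixed $T$, all $k$ and all $t'\ge t+T$,
$$\big|\log\|o_k\|_{t'}-\log\|o_k\|_t\big|\ge1.\tag{6.1}$$

We restrict to times $\tau_0$ at which $g_{\tau_0}M'$ lies in a fixed compact set, with bounded projections onto $E'^\pm$ and bounded classes of unit arcs. By Oseledets' theorem we may also require, for $\tau\le\tau'\le\tau_0$,
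$$\begin{aligned}\|e\|'_{\tau'}&\le Ce^{\beta(\tau_0-\tau)-\theta(\tau'-\tau)}\|e\|'_\tau&&(e\in E'^+),\\ \|e\|'_\tau&\le Ce^{-\theta(\tau_0-\tau)}\|e\|'_{\tau_0}&&(e\in E'^-).\end{aligned}\tag{6.2}$$
Until the end of Step 3, $C$ depends only on these choices.

Next take $\varepsilon_0\ll\varepsilon_2\beta/(dT)$. Outside a set of $\tau$ of upper density at most $\varepsilon_0$, the norms of nonzero classes in $N^{-1}H_1(M',\mathbb Z)$ have a positive lower bound. Choose $\eta_1$ much smaller than this bound, and then $\eta\ll\eta_1$.

Apply Lemma 6.1, and remove from $\mathcal J'$ the exceptional set just mentioned. Let $\mathcal T$ be the set of remaining times $t$. Let $\mathcal T_1$ be the set of large $t_0\in\mathcal T$ such that:

* $\tau_0=t_0-K$ lies in $\mathcal J'$ and satisfies the restrictions above;
* $\mathcal T$ fills at least half of $[t_0,t_0+\rho]$ for every $\rho\le t_0$;
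* the complement of $\mathcal J'$ fills a proportion at most $\beta/(10dT)$ of every interval $[\tau,\tau_0]$ with $\tau\ge0$.

By the Hardy–Littlewood maximal inequality, $\mathcal T_1$ has lower density $1-O(\varepsilon_2)$.

**Step 2: rounding.** Fix $t_0\in\mathcal T_1$. Choose integral classes $u_i$ with $\|e_i^{t_0}-u_i\|'_{\tau_0}\le\eta$. Define linear maps by
$$Lv_i^{t_0}=u_i,\qquad\Psi v_i^{t_0}=e_i^{t_0}-u_i,$$
and write $\Psi=\Psi^++\Psi^-$ according to $E'^\pm$. The norm of $L$ at time $t_0$ is bounded independently of $t_0$.

Let $t\in\mathcal T\cap[t_0,(1+\beta)t_0]$. Then $Nv_i^t$ is an integer combination of the $v_j^{t_0}$, with coefficients $O(e^{\beta t_0})$. Proposition 4.2(b) gives
$$e_i^t=Lv_i^t+\Psi v_i^t+o(1)\quad\text{for }\|\cdot\|'_\tau,\quad\tau\ge2\delta t.\tag{6.3}$$
Indeed, the error lies in $E'^+$ and has norm $O(e^{\alpha't})$ at time zero.

**Step 3: the rounding error is small.** Put
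$$F(t,\tau)=\max_k\frac{\|\Psi^+o_k\|'_\tau}{\|o_k\|_t}.$$
Then $F(t_0,\tau_0)\le C\eta$. We claim that
$$F(t_0,\tau)<\eta_1\quad\text{for }4\delta t_0\le\tau\le\tau_0.\tag{6.4}$$

Suppose instead that $F(t_0,\tau_*)=\eta_1$ at some $\tau_*$ in this range. The function $\log F$ is $1$-Lipschitz in each variable. So $\rho=\tau_0-\tau_*$ is at least $\log(\eta_1/C\eta)$, which is large.

By (6.2) and the intermediate value theorem, for every $t\in[t_0,t_0+\beta\rho]$ there is $\tau(t)$ with
$$|\tau(t)-\tau_*|\le\delta\rho,\qquad F(t,\tau(t))=\eta_1 .$$

Suppose moreover that $t\in\mathcal T$ and $|\tau-\tau(t)|\le1/2$. Some $v_i^t$ then satisfies
$$\eta_1/C\le\|\Psi^+v_i^t\|'_\tau\le C\eta_1,$$
while $\|\Psi^-v_i^t\|'_\tau\le C\eta$ by (6.2). Since $Lv_i^t\in N^{-1}H_1(M',\mathbb Z)$, equation (6.3) shows that $e_i^t$ is more than $\eta$ away from every integral class. By Lemma 6.1, the unit interval centered at $\tau(t)$ misses $\mathcal J'$.

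The set $\mathcal T\cap[t_0,t_0+\beta\rho]$ contains at least $\beta\rho/(2T)$ times that are $T$-separated. For a fraction $1/d$ of them, the maximum defining $F(t,\tau(t))$ is attained at the same $k$. For these times,
$$\log\|\Psi^+o_k\|'_{\tau(t)}=\log\|o_k\|_t+\log\eta_1 .$$
By (6.1), the corresponding values $\tau(t)$ are $1$-separated.

The complement of $\mathcal J'$ therefore has measure at least $\beta\rho/(2dT)$ in an interval of length at most $2\rho$ ending at $\tau_0$. This contradicts the definition of $\mathcal T_1$, and proves (6.4).

**Step 4: independence of $t_0$.** Taking $\tau=4\delta t_0$ in (6.4) gives
$$|y(v)-y'(Lv)|=O(e^{4\delta t_0})\,\|v\|_{t_0}.\tag{6.5}$$

We use one more property of typical $M'$. For large integers $t$ with $g_tM'$ in a given compact set, no nonzero integral class $u$ satisfies both
$$\|u\|'_t\le e^{t/(10g')}\quad\text{and}\quad|y'(u)|\le e^{t/2}.$$
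Indeed, there are $O(e^{t/5})$ classes to consider. Each condition has measure $O(e^{-t/2})$ in period coordinates. Since $g_t$ preserves the measure, Borel–Cantelli applies.

Let $L_0,L_1$ be the maps obtained at two times of $\mathcal T_1$ whose ratio is $1+O(\varepsilon_2)$. Since $4\delta\le 2/5$, this property and (6.5) force $N(L_0-L_1)v_i^{t_0}=0$ for all $i$. The density of $\mathcal T_1$ now shows that $L$ is the same for all large $t_0\in\mathcal T_1$.

Since $4\delta<\theta$, (6.5) shows that $y-y'\circ L$ vanishes on $E^+$. In particular $L\ne0$.

Along $\mathcal T_1$ we also have $|x'(Lv)|=O(e^{-t})\|v\|_t$. So $x'\circ L$ vanishes on every Oseledets line with exponent less than $1$, and is therefore a multiple of $x$. Both $x$ and $x'$ are injective on rational classes. Hence the multiple is nonzero and $L$ is injective.

Exchanging $M$ and $M'$ shows that their genera agree. So $L$ is an isomorphism. ∎

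### 6.3. Passing to a limit

Choose $t_n\to\infty$ in $\mathcal T_1$ with two further properties:

* The surfaces $g_{t_n}M$ lie in a compact set of typical surfaces.
* For each $j\le n$, Lemma 5.2 holds at $t_n$ on both surfaces, with $\varepsilon=\kappa=1/j$, $C_1=j$ and $N=j!$.

This is possible because the exceptional densities can be chosen to have a small sum.

After extraction, $g_{t_n}M\to Y$ and $g_{t_n}M'\to Y'$. The maps induced by $L$ are bounded and have bounded denominators. We may therefore assume that they equal one isomorphism $L:H_1(Y,\mathbb Q)\to H_1(Y',\mathbb Q)$. It preserves vertical periods, and it multiplies horizontal periods by a nonzero constant.

**Lemma 6.3.** $c_{Y'}(Lv)=c_Y(v)$ *for every rational class $v$.*

*Proof.* We may assume $y(v)>0$. Let $v_n$ be the class on $M$ corresponding to $v$ at time $t_n$.

Suppose $c_Y(v)>0$. By Corollary 4.6, the time $y(v_n)$ has a cluster on $M'$ of area at least $c_Y(v)-o(1)$. As in (6.3), its center is $(Lv_n)^++\Psi^+v_n+o(1)$. By (6.4) and (6.2), $\|\Psi^+v_n\|'_{t_n}\to0$. Lemma 5.2 and the continuity of $c$ give $c_{Y'}(Lv)\ge c_Y(v)$.

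Suppose $c_{Y'}(Lv)>0$. The time $y'(Lv_n)=y(v_n)+o(1)$ has a cluster on $M$ of area at least $c_{Y'}(Lv)-o(1)$. Compare it, by Proposition 4.2(b), with the clusters containing the sets $E(v_i^{t_n})$. This shows that its center is $v_n^++o(1)$ for $\|\cdot\|_{t_n}$. Lemma 5.2 gives the reverse inequality. ∎

## 7. Recognizing the surface

### 7.1. Loops determine a typical surface

Write $-Y'$ for $Y'$ rotated by $\pi$.

**Proposition 7.1.** *Let $Y\in\mathcal H$ have dense forward orbit in its component, and let $Y'$ be a surface with one singularity, of any area. Suppose an isomorphism $L$ of rational homology preserves $x$, $y$ and $c$. Then, for one choice of sign, $\pm L$ is induced by a translation equivalence $Y\to\pm Y'$.*

*Proof.* Take a surface $Y_0$ from Lemma 2.1 in the component of $Y$, with rationally independent lengths $\ell_0,\dots,\ell_m$. Choose times along which $g_tY\to Y_0$. On $Y_0$ we have
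$$c(\gamma_*)=1,\qquad c(\gamma_a+k\gamma_*)=\frac{\ell_a}{\ell_0+\dots+\ell_m}\quad(k\in\mathbb Z).\tag{7.1}$$

We first show that $g_tY'$ stays in a compact set. A saddle connection of length $\ell$ on $g_tY'$ is a closed curve with nonzero homology class. So it has nonzero intersection with $Lv$ for some $v$ in the basis $\gamma_*,\gamma_0,\dots,\gamma_m$. Every loop starting in $E(Lv)$ must cross it, whence $c(Lv)=O(\ell)$. By (7.1), $\ell$ is bounded below.

The classes $Lv$ of this basis are integral and have bounded length. After extraction we obtain a limit $Y_0'$, and a map $L$ from the homology of $Y_0$ to that of $Y_0'$ that still preserves $x$, $y$ and $c$.

Since $c(L\gamma_*)=1$ and $y(L\gamma_*)=0$, the surface $Y_0'$ is a union of horizontal cylinders with homologous cores. Two of them would separate it into pieces each containing a singularity. So there is only one. Its core is $L\gamma_*$, because both cores are primitive and $c$ vanishes on non-integral classes.

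On a one-cylinder surface, the classes with $c>0$ and least positive $y$ are the classes $\gamma_a+k\gamma_*$. Hence the two cylinders have the same height. By (7.1), their saddle connections can be labelled so that $\ell'_a=\ell_a$ and $L\gamma_a\equiv\gamma'_a$ modulo the core.

By (2.2), the sum $\sum_{b\ge1}(\Omega_{ab}-\Omega'_{ab})\ell_b$ is an integer multiple of $\ell_0+\dots+\ell_m$. Rational independence gives $\Omega=\Omega'$. Lemma 2.1 now identifies the orders, after possibly rotating $Y'_0$. The twists agree because $L$ preserves $x(\gamma_0)$.

So $\pm L$ is induced by a translation equivalence $Y_0\to\pm Y_0'$. For large $t$ in our sequence, $g_tY$ and $\pm g_tY'$ are close to $Y_0$ and have equal periods. Periods are local coordinates, so these surfaces coincide. ∎

### 7.2. Proof of Theorem 1.1

Let $\mathcal G$ be the set of surfaces with all the almost sure properties used above. Each property concerns one surface, never a pair. Suppose $M,M'\in\mathcal G$ have the same maximal spectral type.

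Dilating or reflecting $M'$ horizontally does not change its vertical flow. After §6 we may therefore assume that $x'\circ L=x$.

By Lemma 6.3 and Proposition 7.1, $\pm L$ identifies $Y$ with $\pm Y'$. Rotating $M'$ by $\pi$ reverses its vertical flow, so we may assume that the sign is $+$.

For large $n$, the surfaces $g_{t_n}M$ and $g_{t_n}M'$ lie in one zippered rectangle chart around $Y$, and they have the same horizontal periods. Thus the vertical flows of $M$ and $M'$ are special flows over the same interval exchange. The difference of their roofs is given by the class $\psi=y-y'\circ L$.

Since $\psi$ vanishes on $E^+$, its Birkhoff sums are
$$\psi(P_k(z))=\psi(P_k(z)^-).$$
Here $P_k(z)^-$ is the class of a horizontal arc inside the base interval. These sums are therefore bounded, and so the difference of the roofs is a coboundary. This proves (4). ∎

### 7.3. Towards Veech surfaces

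Theorem 1.1 does not cover strata with several singularities, or families of measure zero such as the Bouw–Möller surfaces.

The single singularity enters chiefly in Lemma 3.1 and Proposition 7.1, where absolute homology must see every saddle connection. The freedom to vary the roof enters in Lemmas 4.4 and 4.5. On a Veech surface only the direction can vary, so those two lemmas would need a different proof. It is natural to expect that, on a non-arithmetic Veech surface, the spectrum of a typical flow determines its direction up to the commensurator of the Veech group. We do not prove this.

## References

[A] H. Anzai, *Ergodic skew product transformations on the torus*, Osaka Math. J. 3 (1951).

[AF] A. Avila, G. Forni, *Weak mixing for interval exchange transformations and translation flows*, Ann. of Math. 165 (2007).

[AV] A. Avila, M. Viana, *Simplicity of Lyapunov spectra: proof of the Zorich–Kontsevich conjecture*, Acta Math. 198 (2007).

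[BFR] P. Berk, K. Frączek, T. de la Rue, *On typicality of translation flows which are disjoint with their inverse*, arXiv:1703.09111.

[BU] P. Berk, C. Ulcigrai, *Disjointness of rescalings of smooth area preserving flows on surfaces*, arXiv:2606.10714.

[B] A. Bufetov, *Limit theorems for translation flows*, Ann. of Math. 179 (2014).

[C] J. Chaika, *Every ergodic transformation is disjoint from almost every interval exchange transformation*, Ann. of Math. 175 (2012).

[CG] J. Chaika, V. Gadre, *Every transformation is disjoint from almost every non-classical exchange*, arXiv:1110.2474.

[CS] A. Clark, L. Sadun, *When size matters: subshifts and their related tiling spaces*, Ergodic Theory Dynam. Systems 23 (2003).

[DPU] D. Davis, I. Pasquinelli, C. Ulcigrai, *Cutting sequences on Bouw–Möller surfaces: an S-adic characterization*, arXiv:1509.03905.

[FS] C. Foiaş, Ş. Strătilă, *Ensembles de Kronecker dans la théorie ergodique*, C. R. Acad. Sci. Paris 267 (1968).

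[F] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).

[HvN] P. Halmos, J. von Neumann, *Operator methods in classical mechanics II*, Ann. of Math. 43 (1942).

[K] A. Katok, *Interval exchange transformations and some special flows are not mixing*, Israel J. Math. 35 (1980).

[KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).

[KR] P. Koskela, S. Rohde, *Hausdorff dimension and mean porosity*, Math. Ann. 309 (1997).

[MMY] S. Marmi, P. Moussa, J.-C. Yoccoz, *Affine interval exchange maps with a wandering interval*, Proc. London Math. Soc. 100 (2010).

[M] H. Masur, *Interval exchange transformations and measured foliations*, Ann. of Math. 115 (1982).

[V1] W. Veech, *Gauss measures for transformations on the space of interval exchange maps*, Ann. of Math. 115 (1982).

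[V2] W. Veech, *The metric theory of interval exchange transformations I*, Amer. J. Math. 106 (1984).
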